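\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^{2}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\Ex}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\sign}{\operatorname{sign}}

\title{Exotic diffeomorphisms of infinite order on definite 4-manifolds}
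\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct exotic diffeomorphisms of infinite order on closed 4-manifolds with $b_2=0$, and on the connected sum of $\CPb$ with an $S^2$-bundle over $\mathbb{RP}^2$. The latter manifold has $b_2=1$ and $\pi_1=\Z/2$. It contains infinitely many 3-spheres that are topologically isotopic and ambiently diffeomorphic, but pairwise not smoothly isotopic. We also give a closed 4-manifold with $b_2=1$ whose group of exotic mapping classes is not finitely generated. The examples are Dehn twists along $\Sigma(2,3,7)$. We detect them with real-valued homomorphisms, defined when $b^+=0$, that compare the families Bauer--Furuta map with the holonomy of the Dirac determinant line.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A diffeomorphism of a closed smooth 4-manifold $X$ is \emph{exotic} if it represents a non-trivial element of
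\[
\Ex(X):=\operatorname{Ker}\bigl(\pi_0\Diff(X)\to\pi_0\Homeo(X)\bigr).
\]
As with smooth structures, examples get harder to find as $X$ gets smaller, and definite intersection forms are the hardest case. Ruberman's first examples \cite{Ru98,Ru99} have infinite order. They are detected by integer counts of solutions over a path of metrics, and such counts need a positive part of the intersection form in order to avoid reducibles. The method has been pushed down to $b^+=2$, for instance to $2\CP\#10\CPb$ \cite{Ba23b,Qi24}. At the other end, Kang, Park and Taniguchi \cite{KPT26} recently found an exotic diffeomorphism of $S^4$, and of every $\mathbb{F}_2$-homology 4-sphere. Their invariant, due to Lin and Mukherjee \cite{LM}, takes values in $\Z/2$, and their mapping class on $S^4$ has order two. To our knowledge, $\Ex(X)$ was not known to be infinite for any closed definite $X$, including those with $b_2=0$.

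We show that it can be infinite, and even infinitely generated. Our starting point is the work of Konno, Mallick and Taniguchi \cite{KMT}, who combined families Seiberg--Witten theory with charge conjugation to embed $\Sigma(2,3,7)$ exotically in $\CP\#\CPb$. They use constraints on families to show that certain diffeomorphisms do not exist. We turn such a constraint into an invariant of the diffeomorphisms that do exist.

One principle lies behind all of our results. When $b^+=0$ and the Dirac index is zero, the Seiberg--Witten equations trivialize the Dirac determinant line over every loop of 4-manifolds. Hence the holonomy of this line has a preferred logarithm. For a Dehn twist along $\Sigma(2,3,7)$ the holonomy is $-1$, because the Rokhlin invariant is non-zero. A logarithm of $-1$ is non-zero, and so are all its non-zero multiples. We never have to solve the equations or glue their solutions.

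We now describe four applications.

\subsection{Exotic diffeomorphisms of infinite order with $b_2=1$}

Let $r$ be a reflection of $S^2$, and put
\[
L:=(S^2\times S^2)/\bigl((x,y)\sim(r(x),-y)\bigr).
\]
This is an $S^2$-bundle over $\mathbb{RP}^2$. It is a spin rational homology 4-sphere with $\pi_1(L)=\Z/2$.

\begin{thm}\label{thm:main}
The manifold $L\#\CPb$ admits an exotic diffeomorphism of infinite order. More generally, for every $k\geq1$ the abelianization of $\Ex(L\#k\CPb)$ has rank at least $k$.
\end{thm}

The smooth structure here is the standard one. The diffeomorphisms have the following form.

\begin{defn}\label{def:twist}
Let $Y\subset X$ be a smoothly embedded copy of $\Sigma(2,3,7)$, with either orientation, and let $Y\times(-1,3)$ be a bicollar. Let $\beta$ be a smooth function with $\beta(u)=0$ for $u\leq0$ and $\beta(u)=1$ for $u\geq1$. The \emph{Dehn twist} $t_Y$ is given on the bicollar by
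\[
t_Y(y,u)=(e^{2\pi i\beta(u)}\cdot y,\,u),
\]
using the Seifert circle action, and is the identity elsewhere.
\end{defn}

Twists along Seifert 3-manifolds were shown to be exotic in \cite{KMT2}, following the work of Kronheimer and Mrowka \cite{KM20} on $S^3$. On many fillings they have infinite order \emph{relative to the boundary} \cite{KLMM,KPT24}. For closed indefinite examples see \cite{KMT2,Ko26}. An isotopy that fixes the boundary of a filling can be glued to a family on a convenient cap. In a closed manifold an isotopy can move $Y$, and that argument is not available.

\subsection{Rational homology 4-spheres}

The smooth part of the argument needs no information about how $Y$ is embedded.

\begin{thm}\label{thm:criterion}
Let $X$ be a smooth rational homology 4-sphere, and let $Y\subset X$ be a smoothly embedded copy of $\Sigma(2,3,7)$. Then $t_Y$ has infinite order in $\pi_0\Diff(X)$. It also has infinite order in $\pi_0\Diff(X\#Z)$ for every closed definite 4-manifold $Z$ with $b_1(Z)=0$.
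\end{thm}

Such embeddings exist because $\Sigma(2,3,7)$ bounds a rational homology ball, as Fintushel and Stern showed \cite{FS84}.

\begin{thm}\label{thm:QHS}
There is a smooth rational homology 4-sphere $X_0$ with $\pi_1(X_0)=\Z/2*\Z/2$ that admits an exotic diffeomorphism of infinite order. Moreover, $\Ex(\#_kX_0)$ contains $\Z^k$ for every $k\geq1$.
\end{thm}

\subsection{Exotic 3-spheres}

Following \cite{KMT}, call two smooth embeddings of a 3-manifold into $X$ \emph{strongly exotic} if they are related by a topological ambient isotopy and by a diffeomorphism of $X$, but not by a smooth isotopy. Konno, Mukherjee and Taniguchi \cite{KMuT} asked how small such an $X$ can be. The example in \cite{KMT} is a pair of embeddings of $\Sigma(2,3,7)$ into a manifold with $b_2=2$. It is also asked there whether a 3-manifold with trivial mapping class group can be used, so that the images themselves are exotic. At the price of a fundamental group of order two, we obtain $b_2=1$, an infinite family, and the 3-manifold $S^3$.

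\begin{thm}\label{thm:spheres}
There are infinitely many pairwise strongly exotic embeddings of $S^3$ into $L\#\CPb$, and their images are pairwise not smoothly isotopic. The same holds for embeddings of $S^2$ with self-intersection $-1$.
\end{thm}

\begin{rem}
In $S^4$ an orientation-preserving diffeomorphism never changes the smooth isotopy class of an embedding of a closed 3-manifold. Indeed, the image lies in a smooth ball, and the diffeomorphism is isotopic to one that fixes this ball pointwise.
\end{rem}

\subsection{Infinite generation}

The group $\Ex(X)$ can be infinitely generated when $X$ is simply connected and indefinite \cite{Ru99}; see also \cite{Ba23b,Ko24}. By applying our invariants to finite covers we obtain a definite example.

\begin{thm}\label{thm:infinite}
The abelianization of $\Ex\bigl(L\#L\#\CPb\#(S^1\times S^3)\bigr)$ has infinite rank.
\end{thm}

\subsection{Questions and connections}

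Our invariants compare two spin$^c$ structures that differ by a flat line bundle, so they vanish on simply connected manifolds. In particular, they do not address the question in \cite{KPT26} of whether $\CP$ or $S^2\times S^2$ has an exotic diffeomorphism.

\begin{ques}
Is $\Ex(X)$ infinite for some closed simply connected definite $X$? Is $\Ex(L)$ infinite?
\end{ques}

The constraint that we use is due to Baraglia \cite{Ba21,Ba23a}: the first Chern class of the families Dirac index vanishes if $b^+=0$ and the index has rank zero. Our homomorphisms are the associated secondary invariants. The idea of correcting a Seiberg--Witten quantity by index theory when $b^+=0$ is also behind the invariant of homology $S^1\times S^3$'s of Mrowka, Ruberman and Saveliev \cite{MRS}.

\section{Main ingredients}

Manifolds are smooth and oriented, and diffeomorphisms preserve orientation, unless stated otherwise. We write $\sign(X)$ for the signature. A closed connected spin$^c$ 4-manifold $(X,\s)$ is called \emph{admissible} if $b^+(X)=0$ and $c_1(\s)^2=\sign(X)$. The second condition says that the Dirac operator has index zero.

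A \emph{family} $\xi$ over a compact manifold $R$ is a smooth bundle $\pi:E\to R$ of closed 4-manifolds, together with a spin$^c$ structure on the vertical tangent bundle $T^vE$ and the following geometric data: a metric on $T^vE$, a horizontal distribution, and a unitary connection $A$ on the determinant line bundle of the spin$^c$ structure. The data are cylindrical near $\partial R$. The base $R$ will always be a circle or a surface. The fiberwise Dirac operators $D$ define a complex line bundle
\[
\cL(\xi)=\det\operatorname{Ker}D\otimes(\det\operatorname{Coker}D)^*
\]
over $R$. We write $\bar\xi$ for the family with the conjugate spin$^c$ structure and connection. Charge conjugation identifies $\cL(\bar\xi)$ with the complex conjugate of $\cL(\xi)$.

\subsection{A constraint from families Seiberg--Witten theory}

Let $\T=U(1)$ act on $\C^n$ by scalars and trivially on $\R^m$, where $n\geq1$ and $m\geq3$. Put $\Sph=(\C^n\oplus\R^m)^+$. Let $\mathcal{M}_{n,m}$ be the space of based $\T$-equivariant self-maps of $\Sph$ that restrict to the identity on the fixed sphere $S^m$. The next lemma extends the winding number of the determinant from $GL_n(\C)$ to $\mathcal{M}_{n,m}$.

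\begin{lem}\label{lem:e}
To each map $F:K\to\mathcal{M}_{n,m}$ from a connected finite complex one can assign a class $e(F)\in H^1(K;\Z)$, naturally in $K$, with the following properties.
\begin{itemize}
\item[(i)] The class $e(F)$ is unchanged by homotopy, and by suspension by $\C$ or $\R$.
\item[(ii)] Let $K=S^1$. For loops $g$ in $GL_n(\C)$ and $g'$ in $GL_m(\R)$,
\[
e(gF)=e(Fg)=e(F)+\deg(\det g),\qquad e(g'Fg'^{-1})=e(F).
\]
\item[(iii)] If $\bar F$ is the conjugate of $F$ by complex conjugation of $\C^n$, then $e(\bar F)=-e(F)$.
\end{itemize}
\end{lem}

\begin{proof}
We use integral Borel cohomology, with $H^*_\T(\mathrm{pt})=\Z[U]$. Let $CK$ be the cone on $K$, and form the $\T$-space
\[
C_F=(CK_+\wedge\Sph)\cup_F\Sph,
\]
where $F$ is regarded as a map $K_+\wedge\Sph\to\Sph$. We have $C_F/\Sph=(CK/K)\wedge\Sph$. As $K$ is connected, the reduced Borel cohomology of this quotient vanishes in degrees at most $2n+m+1$. So the equivariant Thom class of $\Sph$ extends uniquely to a class $u_F\in\widetilde H^{2n+m}_\T(C_F)\cong\Z$. The fixed set of $C_F$ is $(CK/K)_+\wedge S^m$. After desuspending by $S^m$, the restriction of $u_F$ to the fixed set has the form
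\[
U^n+e(F)\,U^{n-1}+\cdots,\qquad e(F)\in H^2(CK/K)\cong H^1(K).
\]
This defines $e(F)$. It is natural in $K$, and hence homotopy invariant. Suspension by $\C$ multiplies the displayed class by $U$, and suspension by $\R$ does not change it. This proves (i). Complex conjugation sends $U$ to $-U$ and $u_F$ to $(-1)^nu_{\bar F}$, which proves (iii).

For (ii), note that $C_g$ is the Thom space of the sum of $\R^m$ and the bundle over $S^2$ clutched by $g$. Its Thom class restricts to the equivariant Euler class $U^n+c_1U^{n-1}$. Thus $e(g)=\deg(\det g)$, once the sign of the suspension isomorphism is suitably fixed. Naturality for the map $(z,w)\mapsto F(z)g(w)$ on the torus gives
\[
e(Fg)=e(Fg(1))+e(F(1)g).
\]
The first term is $e(F)$, since $GL_n(\C)$ is connected. The map $F(1)$ induces a map $C_g\to C_{F(1)g}$ that is the identity on fixed sets. Comparing coefficients of $U^n$ shows that it pulls $u_{F(1)g}$ back to $u_g$. So the second term is $e(g)$. The case of $gF$ is the same, using the map $C_{gF(1)}\to C_g$ induced by $F(1)$.

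Likewise, $e(g'Fg'^{-1})=e(g'(1)Fg'(1)^{-1})+e(g'F(1)g'^{-1})$. Conjugation by a constant does not change $e$. The last term is the value on $g'$ of a class in $H^1(GL_m(\R);\Z)$, and this group is zero for $m\geq3$.
\end{proof}

Let $\xi$ be a family with admissible fibers. On each fiber consider the monopole map
\[
(a,\phi)\longmapsto\bigl(d^+a-q(\phi),\,D_{A+a}\phi\bigr),
\]
where $a$ is a coexact imaginary 1-form, $\phi$ is a positive spinor and $q$ is the usual quadratic term. This is the Bauer--Furuta map at the point $A$ of the Picard torus, perturbed so as to remove the constant term $F_A^+$. On $\{\phi=0\}$ it is the linear map $d^+$, which is an isomorphism because $b^+=0$.

Finite-dimensional approximation (\cite[Section 2]{BF04}, \cite[Section 2]{BK22}) gives complex vector bundles $V$ and $V'=D^{-1}(V)$ over $R$, a real vector bundle $W$, and a fiberwise based $\T$-map
\[
F:(V'\oplus W)^+\longrightarrow(V\oplus W)^+
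\]
that is the identity on $W^+$. Here the real summands have been identified by $d^+$. Any two approximations are related by suspensions and by homotopies through such maps. The bundles $V$ and $V'$ have the same rank, and there is an identification $\cL(\xi)=\det V'\otimes(\det V)^*$ that is compatible with suspension. After suspending, we assume that $V\neq0$ and that $W$ is trivial of rank at least $3$.

Suppose that $R$ is a circle. Trivializations of $V$, $V'$ and $W$ determine both a trivialization of $\cL(\xi)$ and a loop $F$ in $\mathcal{M}_{n,m}$. By Lemma~\ref{lem:e}(ii) they can be chosen so that $e(F)=0$, and all such choices give homotopic trivializations of $\cL(\xi)$. By Lemma~\ref{lem:e}(i) the resulting homotopy class does not depend on the approximation. We call it the \emph{monopole trivialization}.

\begin{prop}\label{prop:SW}
Let $\xi$ be a family with admissible fibers.
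\begin{itemize}
\item[(a)] Over a circle, the monopole trivializations of $\xi$ and $\bar\xi$ are conjugate.
\item[(b)] Over a compact connected oriented surface $R$ with $\partial R\neq\emptyset$, the monopole trivialization of $\cL(\xi)|_{\partial R}$ extends over $R$.
\end{itemize}
\end{prop}

\begin{proof}
The monopole map of $\bar\xi$ is obtained from that of $\xi$ by conjugating spinors and negating forms. So (a) follows from Lemma~\ref{lem:e}(ii) and (iii).

For (b), take an approximation over $R$, and trivialize $V$, $V'$ and $W$ over all of $R$. This trivializes $\cL(\xi)$ over $R$. On a boundary circle, this trivialization differs from the monopole trivialization by the value of $e(F)\in H^1(R;\Z)$ on that circle. These values add up to zero.
\end{proof}

\subsection{Input from index theory}

The geometric data determine a connection on $T^vE$, and hence a 6-form
\[
\omega=\tfrac1{48}\bigl(c_1(A)^3-c_1(A)\,p_1(T^vE)\bigr)
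\]
on $E$. It is the degree six part of $\hat A(T^vE)e^{c_1(A)/2}$. In the following theorem the fibers need not be admissible.

\begin{thm}[Bismut--Freed \cite{BiF}]\label{thm:BiF}
The line bundle $\cL(\xi)$ has a natural unitary connection with the following properties.
\begin{itemize}
\item[(a)] Its first Chern form is the fiber integral $\int_{E/R}\omega$.
\item[(b)] If $R$ is a circle, its holonomy is $(-1)^{\ind D}\lim_{\delta\to0}\exp(\pm2\pi i\,\bar\eta_\delta)$, with a universal sign $\pm$. Here $\bar\eta_\delta=\frac12(\eta+\dim\operatorname{Ker})$ for the Dirac operator on $E$, where $R$ has length $1/\delta$ and the periodic spin structure.
\end{itemize}
\end{thm}

For a family $\xi$ with admissible fibers over an oriented circle, define
\[
h(\xi):=\frac{i}{2\pi}\oint\alpha\ \in\R,
\]
where $\alpha$ is the connection form of a unit section in the class of the monopole trivialization. Then $e^{2\pi ih(\xi)}$ is the holonomy of $\cL(\xi)$. Proposition~\ref{prop:SW}(a) gives
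\begin{equation}\label{eq:conj}
h(\bar\xi)=-h(\xi).
\end{equation}
For a family over a surface $R$ as in Proposition~\ref{prop:SW}(b), that proposition, Theorem~\ref{thm:BiF}(a) and Stokes' theorem give
\begin{equation}\label{eq:stokes}
\sum_{\gamma\subset\partial R}h(\xi|_\gamma)=\int_E\omega .
\end{equation}

\subsection{Homomorphisms on mapping class groups}

The number $h(\xi)$ depends on the geometric data. We remove this dependence by taking a difference.

Let $\Gamma(X)\subset\pi_0\Diff(X)$ be the subgroup acting trivially on $H_1(X;\Z)$ and on the set of spin$^c$ structures. The action of a diffeomorphism on spin$^c$ structures depends only on its homotopy class \cite{Go97}, so $\Ex(X)\subset\Gamma(X)$.

Let $(X,\s)$ be admissible, and let $\chi:H_1(X;\Z)\to U(1)$ be a character, regarded as a flat line bundle. Let $f$ represent a class in $\Gamma(X)$, and let $\tilde f$ be a lift of $f$ to an automorphism of $\s$. The mapping torus of $\tilde f$, with any geometric data, is a family $\xi$ over the circle. Extend $\chi$ to a flat line bundle on the mapping torus and put
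\[
\lambda_{\s,\chi}(\tilde f):=h(\xi)-h(\xi\otimes\chi).
\]

\begin{prop}\label{prop:lambda}
The number $\lambda_{\s,\chi}(\tilde f)$ depends only on the isotopy class of $\tilde f$, and it is additive under composition. For any diffeomorphism $g$ of $X$, and with the induced lifts understood, we have
\begin{align}
\lambda_{g^*\s,g^*\chi}(g^{-1}\tilde fg)&=\lambda_{\s,\chi}(\tilde f),\label{eq:nat}\\
\lambda_{\bar\s,\chi^{-1}}&=-\lambda_{\s,\chi},\label{eq:odd}\\
\lambda_{\s,\chi\chi'}&=\lambda_{\s,\chi}+\lambda_{\s\otimes\chi,\chi'}.\label{eq:cocycle}
\end{align}
If $b_1(X)=0$, then $\lambda_{\s,\chi}$ descends to a homomorphism $\Gamma(X)\to\R$.
\end{prop}

\begin{proof}
Consider a family $\xi$ with fiber $(X,\s)$ and monodromy in $\Gamma(X)$, over a compact connected oriented surface $R$ with boundary. Suppose that flat extensions of $\chi$ are given over the boundary circles. Since $R$ is homotopy equivalent to a graph and the monodromy acts trivially on $H_1(X)$, the character $\chi$ extends to $E$. Over each boundary circle this extension differs from the given one by a character of the base circle. We correct it by a line bundle with connection pulled back from $R$. The result is a line bundle on $E$ that agrees with the given flat bundles near $\partial E$, and whose Chern form is $\pi^*\theta$ for a 2-form $\theta$ on $R$.

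Twisting $\xi$ by this line bundle replaces $c_1(A)$ by $c_1(A)+2\pi^*\theta$. This changes $\int_E\omega$ by
\[
\frac18\int_E\pi^*\theta\wedge\Bigl(c_1(A)^2-\frac13p_1(T^vE)\Bigr)=\frac{c_1(\s)^2-\sign(X)}{8}\int_R\theta=0 .
\]
By \eqref{eq:stokes}, the numbers $h(\xi|_\gamma)-h(\xi|_\gamma\otimes\chi)$ add up to zero over the boundary circles $\gamma$. Taking $R$ to be a cylinder shows that $\lambda_{\s,\chi}(\tilde f)$ is independent of the choices and is an isotopy invariant. Taking $R$ to be a pair of pants shows that it is additive.

Equations \eqref{eq:nat} and \eqref{eq:cocycle} follow from the definition, and \eqref{eq:odd} follows from \eqref{eq:conj}. Two lifts of $f$ differ by a map $X\to U(1)$, which is null-homotopic if $b_1(X)=0$.
\end{proof}

We will often add connected summands before evaluating these homomorphisms.

\begin{lem}\label{lem:sum}
Let $M$ and $Z$ be closed connected 4-manifolds with $b_1(M)=0$, and form $M\#Z$ at a ball $D^4\subset M$. Let $\Phi$ be a homomorphism from $\Gamma(M\#Z)$ to a real vector space. Then there is a homomorphism on $\Gamma(M)$ that takes the value $\Phi(f\#\id)$ on every $f$ that is the identity near $D^4$.
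\end{lem}

\begin{proof}
The map $\pi_0\Diff(M\ \mathrm{rel}\ D^4)\to\pi_0\Diff(M)$ is onto. Its kernel is a quotient of the fundamental group of the frame bundle of $M$, so it has finite abelianization. The preimage of $\Gamma(M)$ maps to $\Gamma(M\#Z)$ by $f\mapsto f\#\id$. The composite with $\Phi$ vanishes on the kernel.
\end{proof}

\subsection{Input from topological 4-manifolds}

We need two special cases of the computation by Orson and Powell of the topological mapping class groups of simply connected 4-manifolds with boundary.

\begin{thm}[{\cite[Theorem A]{OP}}]\label{thm:OP}
Let $M$ be a compact simply connected topological 4-manifold whose boundary components are integral homology spheres. Let $f$ be a homeomorphism of $M$ that fixes $\partial M$ pointwise.
\begin{itemize}
\item[(a)] If $\partial M$ is connected and $f$ acts trivially on $H_2(M)$, then $f$ is isotopic to the identity relative to $\partial M$.
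\item[(b)] If $\partial M$ has two components and $H_2(M)=0$, then $\pi_0\Homeo(M,\partial M)\cong\Z/2$. In particular, $f^2$ is isotopic to the identity relative to $\partial M$.
\end{itemize}
\end{thm}

\section{Dehn twists along $\Sigma(2,3,7)$}

In this section we evaluate the homomorphisms modulo $2$ on a Dehn twist, and prove Theorem~\ref{thm:criterion}.

\subsection{The holonomy of a twist}

Let $P$ be the plumbing of $(-2)$-spheres along the star-shaped graph with legs of lengths $1$, $2$ and $6$. It is spin, its intersection form is $-E_8\oplus H$, and its boundary is $-\Sigma(2,3,7)$. The Seifert action extends to a circle action on $P$ that fixes the central sphere and rotates its normal planes with weight one \cite{Or72}. Looking at a point of that sphere, we see that the full rotation lifts to $-1$ on the spin structure.

Let $(X,\s)$ be admissible, and let $Y\subset X$ be a separating copy of $\Sigma(2,3,7)$. Write $\nu=Y\times(-1,3)$ for the bicollar and $t=t_Y$. Cut $X$ along $Y\times\{2\}$ into $X_1$ and $X_2$, where $X_1$ contains the support of $t$.

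Since $Y$ is a homology sphere, we may identify $\s|_\nu$ with the spin$^c$ structure of the unique spin structure on $\nu$. By the first paragraph, $t|_\nu$ has a spin lift that equals $+1$ for $u\geq1$ and $-1$ for $u\leq0$. Extending by these two constants gives a lift $\tilde t$ of $t$ to $\s$. This construction applies to every spin$^c$ structure, and $t$ acts trivially on $H_1(X)=H_1(X_1)\oplus H_1(X_2)$. So $t\in\Gamma(X)$.

Call geometric data on the mapping torus of $\tilde t$ \emph{adapted} if
\begin{itemize}
\item $A$ is induced by a connection on $X$ that is trivial on $\nu$, and
\item outside a compact subset of $\nu$, the metric and the horizontal distribution are those of a product with $S^1$.
\end{itemize}
Let $\kappa(\s)$ be the value of $h$ on this mapping torus with adapted data.

\begin{lem}\label{lem:half}
The number $\kappa(\s)$ is independent of the choices, and $\kappa(\s)\in\frac12+\Z$.
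\end{lem}

\begin{proof}
Two identifications of $\s$ over the bicollar differ by a null-homotopic gauge transformation. It extends over $X$, so they give isomorphic families. For a fixed identification, any two sets of adapted data are joined by a path of adapted data. The resulting family over $S^1\times[0,1]$ has $\omega=0$. Indeed, $c_1(A)=0$ over $\nu$, and elsewhere $\omega$ is pulled back from the 5-manifold $X\times[0,1]$. By \eqref{eq:stokes}, $\kappa(\s)$ is well defined.

It remains to show that the holonomy of $\cL$ is $-1$. Orient $P$ so that $\partial P=\partial X_1$, and put $N=X_1\cup(-P)$. The structure $\s|_{X_1}$ and the spin structure of $P$ give a spin$^c$ structure on $N$, and $\tilde t$ extends to $N$ by the identity.

\emph{Step 1: the holonomies for $(X,\tilde t)$ and $(N,\tilde t)$ agree.} Attach $Y\times D^1\times D^1$ to $\bigl(X\sqcup(P\cup-P)\bigr)\times[0,1]$, along a thin neighborhood of $Y\times\{2\}$ in $X$ and along the neck of $P\cup-P$. This is a spin$^c$ cobordism
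\[
X\sqcup(P\cup-P)\ \longrightarrow\ N\sqcup(P\cup X_2).
\]
The automorphism $\tilde t\times\id$ extends over it by the identity, and the connection extends by the trivial connection. Let $\mathcal{W}$ be the 6-dimensional mapping torus. Give it a metric that is cylindrical near the boundary, and that is a product with a circle of length $1/\delta$ outside $\nu\times[0,1]$. The degree six index density of $\mathcal{W}$ vanishes identically: near every point, either $c_1(A)=0$ or the density is pulled back from a 5-manifold. By the Atiyah--Patodi--Singer theorem \cite{APS}, the sums of the invariants $\bar\eta_\delta$ at the two ends agree modulo $\Z$. The sums of the fiberwise indices at the two ends also agree, by cobordism invariance. By Theorem~\ref{thm:BiF}(b), the products of the holonomies at the two ends are equal. The families with fibers $P\cup-P$ and $P\cup X_2$ are constant, so they have trivial holonomy. This completes Step 1.

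\emph{Step 2: the holonomy for $(N,\tilde t)$ is $(-1)^{\ind D_N}$.} For $v\in[0,1]$ define $t_v:N\to N$ to be $(y,u)\mapsto(e^{2\pi iv\beta(u)}y,u)$ on $\nu\cap X_1$, the rotation by $e^{2\pi iv}$ on $P$, and the identity elsewhere. This is an isotopy from $\id$ to $t$. Lift it so that it equals $-1$ on $X_1\setminus\nu$. The lift is an isotopy from the constant $-1$ to $\tilde t$. It defines a family over $S^1\times[0,1]$, with $\omega=0$ for the same reason as before. By Theorem~\ref{thm:BiF}(a), the holonomy for $\tilde t$ equals that for the constant $-1$. This constant acts on the determinant line by $(-1)^{\ind D_N}$.

\emph{Step 3: $\ind D_N$ is odd.} By Donaldson's theorem \cite{Do87} the intersection form of $X$ is diagonal. Admissibility says that all coordinates of $c_1(\s)$ in a diagonal basis are $\pm1$. The form of $X_1$ is an orthogonal summand, so it is spanned by a subset of that basis. Hence $c_1(\s|_{X_1})^2=\sign(X_1)$, and
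\[
\ind D_N=\frac{c_1(\s|_{X_1})^2-\sign(X_1)+\sign(P)}{8}=\pm1.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:key}
Let $(X,\s)$ be admissible, and let $Y\subset X$ be a separating copy of $\Sigma(2,3,7)$. Suppose that a diffeomorphism $g$ of $X$ is the identity near $Y$ and satisfies $g^*c_1(\s)=-c_1(\s)$ in $H^2(X;\Q)$. Then there is a character $\chi$ with $\s\otimes\chi\cong\overline{g^*\s}$, and for any such $\chi$ the number $\lambda_{\s,\chi}(\tilde t)$ is an odd integer.
\end{prop}

\begin{proof}
The structures $\s$ and $\overline{g^*\s}$ differ by a torsion class, so $\chi$ exists. Choose the bicollar $\nu$ thin enough that $g$ is the identity on it. The flat bundle $\chi$ is trivial on $\nu$. So each of the following operations takes an adapted mapping torus to another one: twisting by $\chi$, conjugation, and pullback by $g$. Using \eqref{eq:conj} we get
\[
\lambda_{\s,\chi}(\tilde t)=\kappa(\s)-\kappa(\overline{g^*\s})=\kappa(\s)+\kappa(g^*\s)=2\kappa(\s).
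\]
This is odd by Lemma~\ref{lem:half}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:criterion}}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Since $b_1(X)=0$, the hypersurface $Y$ separates. Every spin$^c$ structure $\s_0$ on $X$ is admissible and has $c_1(\s_0)=0$ rationally. By Proposition~\ref{prop:key} with $g=\id$, some homomorphism $\Gamma(X)\to\R$ is non-zero on $t_Y$. So $t_Y$ has infinite order.

For the second statement, we may reverse the orientations of $X$ and $Z$ and assume that $Z$ is negative definite. By Donaldson's theorem $Z$ has an admissible spin$^c$ structure $\mathfrak{z}$. Attach a second copy of $Z$ next to the first, and let $g$ be a diffeomorphism of $X\#Z\#Z$ that exchanges the two copies and is the identity near $Y$. Then Proposition~\ref{prop:key} applies to $\s_0\#\mathfrak{z}\#\bar{\mathfrak{z}}$. By Lemma~\ref{lem:sum}, some homomorphism $\Gamma(X\#Z)\to\R$ is non-zero on $t_Y$.
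\end{proof}

\section{Exotic diffeomorphisms of small 4-manifolds}

In this section we construct the examples and prove Theorems~\ref{thm:main} and~\ref{thm:QHS}.

\subsection{The examples}\label{sec:examples}

\begin{lem}\label{lem:L}
The manifold $L$ has two spin structures, and they induce its two spin$^c$ structures. They are exchanged by a diffeomorphism of $L$ that is the identity on a ball.
\end{lem}

\begin{proof}
Regard $S^2\times S^2$ as a submanifold of $\R^3\oplus\R^3$. This trivializes its stable tangent bundle, equivariantly for $O(3)\times O(3)$. The deck involution is $\operatorname{diag}(-1,1,1,-1,-1,-1)$. Its two lifts $\pm e_1e_4e_5e_6\in\mathrm{Spin}(6)$ have square $1$, and they define the two spin structures of $L$. These are distinct as spin$^c$ structures, because the Bockstein $H^1(L;\Z/2)\to H^2(L;\Z)=\Z/2$ is an isomorphism. The map $\operatorname{diag}(1,-1,1,-1,1,1)$ descends to an orientation-preserving diffeomorphism of $L$, and it sends $e_1e_4e_5e_6$ to its negative. Isotope it to be the identity on a ball.
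\end{proof}

Kawauchi \cite{Ka09} showed that every strongly negative amphichiral knot is slice in a certain rational homology ball. Levine \cite{Le23} showed that this ball is always the punctured manifold $L^\circ$. In particular, the figure-eight knot $4_1$ bounds a smooth disk in $L^\circ$. Since $4_1$ is amphichiral and $b_2(L)=0$, its $0$-trace $T_0$ embeds in $L$.

Blow up $L$ at a point $p$ in the interior of the core of the 2-handle of $T_0$, using a chart in which the core is a complex line. Let $S$ be the exceptional sphere. The 0-handle of $T_0$ and a neighborhood of the proper transform of the core form a copy $T$ of the $(-1)$-trace of $4_1$. Thus
\[
L\#\CPb=B\cup_YT,\qquad Y=S^3_{-1}(4_1)\cong\pm\Sigma(2,3,7).
\]
The generator of $H_2(T)$ is rationally homologous to $\pm S$, and $B$ is a rational homology ball. The map $\pi_1(B)\to\pi_1(L\#\CPb)$ is onto, and its kernel is normally generated by a meridian of the core of the 2-handle of $T$. That meridian bounds the punctured sphere $S$ in $B$. Hence $\pi_1(B)=\Z/2$.

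Next, take the connected sum with a second copy of $L$, at a point $q$ in the 0-handle of $T$. In $T\#L$ the 0-handle has been replaced by $L^\circ$. A slice disk for $4_1$ in $L^\circ$ and the core of the 2-handle form an embedded sphere
\[
S'\subset\operatorname{int}(T\#L).
\]
It is rationally homologous to $\pm S$, so it has square $-1$. Unlike $S$, it is disjoint from $Y$. Blowing it down turns $T\#L$ into a rational homology ball $B'$. We define
\begin{equation}\label{eq:X0}
X_0:=B\cup_YB',\qquad\text{so that}\qquad X_0\#\CPb\cong L\#L\#\CPb .
\end{equation}
Thus $X_0$ is a rational homology 4-sphere with fundamental group $\Z/2*\Z/2$.

The twist $t_Y$ can be pushed into a thin boundary collar of either $T$ or $B$.

\begin{lem}\label{lem:top}
The twist $t_Y$ is topologically isotopic to the identity in $T$, and $t_Y^2$ is topologically isotopic to the identity in $B$. Both isotopies fix the boundary.
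\end{lem}

\begin{proof}
The first claim is Theorem~\ref{thm:OP}(a).

For the second we work in the topological category. By Freedman \cite{Fr82}, $Y$ bounds a compact contractible manifold $\Delta$, and the double of $\Delta$ is homeomorphic to $S^4$. The interior connected sum $J=(-\Delta)\#\Delta$ is a simply connected homology cobordism from $Y$ to $Y$. We claim that $B$ is homeomorphic to $B\cup_YJ$.

The closed manifold $J\cup_\partial(Y\times[0,1])$ is the double of $\Delta$ with a tube $S^3\times[0,1]$ added. So it is $S^1\times S^3$, and it bounds $Q=D^2\times S^3$. Since $Y$ is connected and does not separate $\partial Q$, it generates $H_3(Q)$. Hence $Y\to Q$ is a homology equivalence, and $J\to Q$ is a homotopy equivalence.

Glue $Q$ to $B\times[0,1]$ by identifying $Y\times[0,1]\subset\partial Q$ with a boundary collar of $B\times\{1\}$. The result is a cobordism relative to the boundary from $B$ to $B\cup_YJ$, homotopy equivalent to $B\cup_YQ$. The inclusion of $B\cup_YJ$ is a homotopy equivalence, because $J\to Q$ is one. The map $\pi_1(Y)\to\pi_1(B)=\Z/2$ is trivial, as $\pi_1(Y)$ is perfect. So $\pi_1(B\cup_YQ)=\pi_1(B)$, and the universal cover of $B\cup_YQ$ is obtained from that of $B$ by attaching two copies of $Q$ along copies of $Y$. Therefore the inclusion of $B$ is also a homotopy equivalence. The group $\Z/2$ is good and has trivial Whitehead group. The claim now follows from the topological $s$-cobordism theorem \cite[Theorem 7.1A]{FQ}.

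By the claim, $\partial B$ has a neighborhood in $B$ homeomorphic to $\Delta$ minus an open ball. We may take $t_Y$ to be supported in this neighborhood, and Theorem~\ref{thm:OP}(b) applies.
\end{proof}

\subsection{The homomorphisms on connected sums}

Let $L_r=\#_rL$, and let $N$ be one of the manifolds
\[
L_r\#k\CPb,\qquad L_r\#k\CPb\#(S^1\times S^3).
\]
Let $S_1,\dots,S_k$ be the exceptional spheres. Any embedded $(-1)$-sphere has a \emph{reflection}. This is the diffeomorphism, supported in a small neighborhood of the sphere, that comes from complex conjugation of $\CPb$ isotoped to be the identity on a ball. Write $\rho_j$ for the reflection in $S_j$.

Let $\sigma$ be a spin structure on $L_r$, and let $\epsilon\in\{\pm1\}^k$. They determine an admissible spin$^c$ structure $(\sigma,\epsilon)$ on $N$ whose first Chern class has value $\epsilon_j$ on $S_j$. Its conjugate is $(\sigma,-\epsilon)$, and $\rho_j$ acts on it by changing the sign of $\epsilon_j$. Let $\chi:H_1(L_r)\to\{\pm1\}$ be a character, extended trivially over the other summands. Every torsion class in $H^2(N;\Z)$ comes from such a $\chi$. Put
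\[
\Phi_{\sigma,\chi}(f)(\epsilon):=\lambda_{(\sigma,\epsilon),\chi}(\tilde f).
\]

\begin{prop}\label{prop:Phi}
\leavevmode
\begin{itemize}
\item[(a)] $\Phi_{\sigma,\chi}$ is a homomorphism from $\Gamma(N)$ to the space of odd real functions on $\{\pm1\}^k$.
\item[(b)] If $f$ is the identity near $S_j$, then $\Phi_{\sigma,\chi}(f)$ does not depend on $\epsilon_j$.
\item[(c)] If $f$ is the identity on each summand $L^\circ$ on which $\chi$ is non-trivial, then $\Phi_{\sigma,\chi}(f)=0$.
\item[(d)] Let $Y\subset N$ be a separating copy of $\Sigma(2,3,7)$. Suppose that $Y$ is disjoint from $S_j$ for all $j\neq i$, and from some embedded sphere $S_i'$ that is rationally homologous to $\pm S_i$. Then
\[
\Phi_{\sigma,\chi}(t_Y)(\epsilon)=a(\sigma,\chi)\,\epsilon_i,
\]
where the real numbers $a(\sigma,\chi)$ are not all zero.
\end{itemize}
\end{prop}

\begin{proof}
Write $\s=(\sigma,\epsilon)$. By Lemma~\ref{lem:L} there is a diffeomorphism $d$, supported in the summands $L^\circ$ on which $\chi$ is non-trivial, with $d^*\s=\s\otimes\chi$. It acts trivially on $H_1(N)$. Since $\chi^2=1$, equation \eqref{eq:cocycle} gives $\lambda_{\s\otimes\chi,\chi}=-\lambda_{\s,\chi}$. Together with \eqref{eq:nat} this gives
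\begin{equation}\label{eq:d}
\lambda_{\s,\chi}(\tilde f)=-\lambda_{\s,\chi}(d^{-1}\tilde fd).
\end{equation}
A gauge transformation $N\to U(1)$ is homotopic to its pullback by $d$. So \eqref{eq:d} shows that $\lambda_{\s,\chi}$ vanishes on gauge transformations, and it descends to $\Gamma(N)$ even when $b_1(N)=1$. The function $\Phi_{\sigma,\chi}(f)$ is odd by \eqref{eq:odd}. This proves (a).

In (b), $f$ commutes with $\rho_j$, and we apply \eqref{eq:nat}. In (c), $f$ commutes with $d$, and we apply \eqref{eq:d}.

In (d), parts (a) and (b) show that $\Phi_{\sigma,\chi}(t_Y)$ is an odd function of $\epsilon_i$ alone. So it has the stated form. Let $g$ be the product of the reflection in $S_i'$ and the reflections $\rho_j$ for $j\neq i$. Then $g$ is the identity near $Y$, and it acts as $-1$ on $H^2(N;\Q)$. By Proposition~\ref{prop:key}, $a(\sigma,\chi)$ is odd for some $\chi$.
\end{proof}

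\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:QHS}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $M=L\#k\CPb$ be the blow-up of $L$ at points $p_1,\dots,p_k$, and fix one more point $q$. For each $i$, isotope the embedding of $T_0$ so that
\begin{itemize}
\item the core of its 2-handle passes through $p_i$ as a complex line,
\item its 0-handle contains $q$ in the interior, and
\item it misses $p_j$ for all $j\neq i$.
\end{itemize}
As in Section~\ref{sec:examples}, we get copies $T_i\subset M$ of $T$, with boundaries $Y_i$. By Lemma~\ref{lem:top}, the twists $t_i=t_{Y_i}$ lie in $\Ex(M)$.

Form $N=M\#L=L_2\#k\CPb$ at the point $q$. The hypersurface $Y_i$ is disjoint from $S_j$ for $j\neq i$, and from the sphere $S_i'\subset T_i\#L$. By Lemma~\ref{lem:sum}, each $\Phi_{\sigma,\chi}$ induces a homomorphism on $\Gamma(M)$, and hence on $\Ex(M)$. By Proposition~\ref{prop:Phi}(d), it sends $t_i$ to $a_i(\sigma,\chi)\epsilon_i$, where no $a_i$ is identically zero.

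Suppose that $\sum n_i[t_i]=0$ in the abelianization of $\Ex(M)$. Then $\sum n_ia_i(\sigma,\chi)\epsilon_i=0$ for all $\sigma$, $\chi$ and $\epsilon$. The functions $\epsilon_i$ are linearly independent, so $n_ia_i=0$ for every $i$. Thus every $n_i$ is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:QHS}]
Form $M=\#_kX_0$ using small balls in the copies of $B'$, chosen away from the images of $S$ and $S'$. Let $t_i$ be the twist along the copy $Y_i$ of $Y$ in the $i$-th summand. The $t_i$ have disjoint supports, so they commute. By Lemma~\ref{lem:top}, $t_i^2\in\Ex(M)$.

By \eqref{eq:X0}, blowing up once in each copy of $B'$ gives $L_{2k}\#k\CPb$. In this manifold each $Y_i$ satisfies the hypothesis of Proposition~\ref{prop:Phi}(d) for the index $i$. As in the previous proof, Lemma~\ref{lem:sum} shows that the $t_i$ are linearly independent in the abelianization of $\Gamma(M)$. So $t_1^2,\dots,t_k^2$ generate a subgroup $\Z^k$ of $\Ex(M)$.
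\end{proof}

\section{Exotic 3-spheres}

In this section we show that no non-zero power of the twist preserves the connected sum decomposition of $L\#\CPb$.

\begin{proof}[Proof of Theorem~\ref{thm:spheres}]
Let $M=L\#\CPb$, and let $t=t_Y\in\Ex(M)$ be as in Section~\ref{sec:examples}. Let $\iota:S^3\to M$ parametrize the boundary of a small tubular neighborhood of the exceptional sphere $S$. It splits $M$ into $L^\circ$, which contains $q$, and $(\CPb)^\circ$. The embeddings $t^n\circ\iota$, for $n\in\Z$, are related by diffeomorphisms of $M$ and by topological ambient isotopies. We must show that $t^n(\iota(S^3))$ is not smoothly isotopic to $\iota(S^3)$ if $n\neq0$.

Suppose that it is. Then $t^n$ is isotopic to a diffeomorphism that preserves $\iota(S^3)$. This diffeomorphism preserves each side, because the two sides have different fundamental groups. By Cerf's theorem \cite{Ce68}, we may isotope it to be the identity near $\iota(S^3)$. So $t^n=f_1f_2$ in $\pi_0\Diff(M)$, where $f_1$ is supported in $L^\circ$ and $f_2$ in $(\CPb)^\circ$. Both lie in $\Gamma(M)$, since their product does. After a further isotopy in $L^\circ$, the map $f_1$ is the identity near $q$.

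Consider the homomorphisms $\Phi_{\sigma,\chi}$ on $\Gamma(M)$ that come from $M\#L$, as in the proof of Theorem~\ref{thm:main}. By Proposition~\ref{prop:Phi}(a) and (b), the function $\Phi_{\sigma,\chi}(f_1)$ is both odd and constant, so it is zero. By Proposition~\ref{prop:Phi}(c), $\Phi_{\sigma,\chi}(f_2)=0$. Hence $n\,\Phi_{\sigma,\chi}(t)=0$ for all $\sigma$ and $\chi$. By Proposition~\ref{prop:Phi}(d), $n=0$.

The 2-spheres $t^n(S)$ are likewise topologically isotopic and ambiently diffeomorphic. A smooth isotopy between two of them would give one between the boundaries $t^n(\iota(S^3))$ of their tubular neighborhoods.
\end{proof}

\section{Infinite generation}

A fixed manifold has only finitely many admissible spin$^c$ structures. To detect infinitely many independent classes we pass to finite covers.

\begin{proof}[Proof of Theorem~\ref{thm:infinite}]
Write $L\#L\#\CPb=B\cup_Y(T\#L)$ as in Section~\ref{sec:examples}. Form $M=L\#L\#\CPb\#(S^1\times S^3)$ at a ball in $T\#L$ that misses $S$ and $S'$. Let $t=t_Y$. By Lemma~\ref{lem:top}, $t^2\in\Ex(M)$.

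View $M$ as $S^1\times S^3$ with the three other summands attached inside one ball. We call that ball, together with these summands, the \emph{block}. It contains $Y$, $S$ and $S'$. Let $\psi$ be the diffeomorphism of $M$ that slides the summand $\CPb$ once around a generator of $\pi_1(S^1\times S^3)$, away from the two copies of $L^\circ$. Put
\[
f_j=\psi^j\,t^2\,\psi^{-j}\in\Ex(M).
\]
We show that for every $n\geq2$ the classes $f_0,\dots,f_{n-1}$ are linearly independent in the abelianization of $\Ex(M)$.

The $n$-fold cyclic cover of $M$ along the circle is
\[
N=L_{2n}\#n\CPb\#(S^1\times S^3).
\]
It contains $n$ copies of the block, indexed by $i\in\Z/n$. A class in $\Ex(M)$ has a lift to $N$ that is topologically isotopic to the identity. This lift is unique, because non-trivial deck transformations permute the classes $[S_i]$ non-trivially. So lifting defines a homomorphism $\Ex(M)\to\Ex(N)$, which we write as $f\mapsto\hat f$.

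We have $\hat f_0=\prod_it_i^2$, where $t_i$ is the twist in the $i$-th block. By Proposition~\ref{prop:Phi}(d), $\Phi_{\sigma,\chi}(t_i)=a_i(\sigma,\chi)\epsilon_i$. Choose $\sigma$ and $\chi$ with $a:=a_0(\sigma,\chi)\neq0$. Write $\chi=\chi_0\chi'$, where $\chi_0$ is trivial outside block $0$ and $\chi'$ is trivial on block $0$. By \eqref{eq:cocycle} and Proposition~\ref{prop:Phi}(c),
\[
a=a_0(\sigma,\chi_0)+a_0(\sigma\otimes\chi_0,\chi')=a_0(\sigma,\chi_0).
\]
Proposition~\ref{prop:Phi}(c) also gives $a_i(\sigma,\chi_0)=0$ for $i\neq0$. Hence $\Phi_{\sigma,\chi_0}(\hat f_0)=2a\,\epsilon_0$.

The slide $\psi$ has a lift $\hat\psi$ that is the identity on every copy of $L^\circ$ and, with a suitable numbering of the blocks, takes $S_i$ to $S_{i+1}$. This lift acts trivially on $H_1(N)$. On a spin$^c$ structure $(\sigma,\epsilon)$ it fixes $\sigma$ and shifts the coordinates of $\epsilon$. Since $\hat f_j=\hat\psi^j\hat f_0\hat\psi^{-j}$, equation \eqref{eq:nat} gives
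\[
\Phi_{\sigma,\chi_0}(\hat f_j)=2a\,\epsilon_j .
\]
For $j=0,\dots,n-1$ these functions are linearly independent.
\end{proof}

\end{document}
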